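\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\P{\mathbf P}\def\E{\mathbf E}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cA{\mathcal A}\def\cS{\mathcal S}

\title[Near-critical limit of LPP with a defect line]{The near-critical scaling limit of exponential last-passage percolation with a defect line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that exponential last-passage percolation with a weakly reinforced diagonal, equivalently TASEP with a slow bond, has a nontrivial scaling limit in the window where the defect begins to be felt. The limit is a new random directed metric. It is a measurable function of the directed landscape, and it depends on the law of the diagonal weights through one number only. The convergence follows from a classification theorem: the attractive defects of the directed landscape along a line form a single one-parameter family. As applications, we obtain the exact criterion for Tracy--Widom fluctuations to survive the defect, and a universal crossover law for the current through a slow bond. No exact formula for the perturbed model is used.
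\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Purpose of this work}

Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS} showed that probabilistic arguments control the geodesics of exponential last-passage percolation (LPP) to optimal order. A main motivation for such arguments is the hope of reaching models that are not exactly solvable. This paper treats the best-known non-solvable perturbation of their model, in which the weights on the diagonal are increased. We construct its scaling limit and prove that the limit is universal.

\subsection{The slow bond problem}

Janowsky and Lebowitz \cite{JL} asked whether lowering the rate of one bond of TASEP from $1$ to $1-\epsilon$ always lowers the maximal current. In LPP terms, the diagonal weights get rate $1-\epsilon$, the time constant becomes $4+\Xi(\epsilon)$, and the maximal current is its reciprocal \cite{Sep}. Basu, Sidoravicius and Sly \cite{BSS} proved that $\Xi(\epsilon)>0$ for all $\epsilon>0$. Sarkar, Sly and Zhang \cite{SSZ} proved that $\Xi(\epsilon)$ vanishes faster than every power of $\epsilon$, in line with the prediction of \cite{CLST}.

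At $\epsilon=0$ the model converges to the directed landscape $\cL$ \cite{DOV,DV}. For fixed $\epsilon>0$ the geodesic is pinned to the diagonal and the fluctuations are Gaussian \cite{BSS,BSaS}. To our knowledge, no limit theorem was available for the transition between these regimes, and no candidate limit had been constructed. The difficulty is that the defect is marginal \cite{TL,HN}: a geodesic of length $n$ visits the diagonal about $n^{1/3}$ times, and its weight fluctuates on the same scale. The effect of the defect therefore builds up over a diverging number of scales.

\subsection{Overview of main results and methodology}

Theorem \ref{TLim} states that the rescaled model converges whenever $n^{2/3}\Xi$ converges to a finite limit. We use $\Xi$ itself as the parameter, so its asymptotics are not needed. Theorem \ref{TClass} classifies the possible limits.

Tightness is short, and the work lies in uniqueness. It has three steps.
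\begin{enumerate}[(1)]
\item A defect whose macroscopic effect is bounded is weak on all small scales (Proposition \ref{PWeak}).
\item In a weak defect, any two local modifications near the line look proportional from a larger scale, up to a polynomially small error (Proposition \ref{PCon}). This is an ergodic theorem, across scales, for a geodesic conditioned to visit the line.
\item We switch the unknown defect off in short time blocks, and switch an explicit defect on at the rate that preserves the mean. By (2) the metric hardly changes (Proposition \ref{PApp}). The explicit defects are totally ordered, so all defects are.
\end{enumerate}

\subsection{Related literature}

Step (1) is a compactness version of the idea of \cite{BSS}, which averages over the position of the defect and adds up gains from many scales. The plan of step (2) resembles the coupling across scales by which Garban, Pete and Schramm treated near-critical percolation \cite{GPS}. We carry it out with Lyapunov functions, as in Harris' theorem \cite{HM}, and with results of \cite{SV,DSV} on the unperturbed landscape. Step (3) is an interpolation in the style of \cite{AG}. Exchanging time blocks was used to characterize $\cL$ in \cite{DZ}. The critical two-dimensional stochastic heat flow \cite{CSZ} is another limit produced by a marginal perturbation. There the unperturbed object is the heat flow, and a chaos expansion is available.

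\subsection{Organization of the paper}

Section \ref{SModel} gives the model and the known inputs, and Section \ref{SRes} the results. Section \ref{SComp} proves tightness. Sections \ref{SEst} and \ref{SCon} carry out step (2). Section \ref{SPf} contains steps (1) and (3) and finishes the proofs.

\subsection*{Notation and conventions}

The constants $C,c>0$ may change from line to line. A family of random variables is \emph{light} if it obeys a common bound $\P\{|N|>\lambda\}\le C\exp\{-\lambda^c\}$. The letter $N$ denotes a light variable that is at least $2$, and $\|\cdot\|_k$ is the $L^k$ norm. A \emph{scale} is an integer power of $4$; expressions such as $r^{1/2}$ are rounded when they serve as scales. We write $|(x,y)|=\max\{|x|,|y|\}$.

\section{Last-passage percolation and the landscape with a defect line}\label{SModel}

\subsection{The lattice model}

Let $\omega(i,j)$, $(i,j)\in\Z^2$, be i.i.d.\ $\mathrm{Exp}(1)$ weights. Let $\omega'=\omega$ off the diagonal. On the diagonal, let the pairs $(\omega(i,i),\omega'(i,i))$ be i.i.d.\ and independent of the other weights, with
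\begin{equation}\label{EAss}
\omega'(0,0)\ge\omega(0,0),\qquad \E\exp\{b\,\omega'(0,0)\}\le 2
\end{equation}
for a fixed $b>0$. The slow bond is the case $\omega'(i,i)=\omega(i,i)/(1-\epsilon)$. Write $T$ and $T'$ for the maximal weights of up-right paths, omitting the first vertex, and set
\[
\Xi=\lim_{n\to\infty}n^{-1}\E T'((0,0),(n,n))-4 .
\]
Let $(x,s)_n$ be a lattice point nearest to $(sn+2^{2/3}xn^{2/3},\,sn-2^{2/3}xn^{2/3})$. On $\R^4_\uparrow=\{(x,s;y,t):s<t\}$ define
\[
\cL_n(x,s;y,t)=\frac{T((x,s)_n,(y,t)_n)-4(t-s)n}{2^{4/3}n^{1/3}},
\]
and define $\cL_n'$ from $T'$ in the same way. The diagonal becomes \emph{the line} $x=0$. Convergence on $\R^4_\uparrow$ is uniform on compact sets.

\subsection{Known inputs}

The following facts concern only the unperturbed model.
\begin{enumerate}[(L1)]
\item $\cL_n\to\cL$ in law \cite{DV}. The landscape is continuous, has independent time increments, and satisfies the composition law $\cL(u;v)=\max_z\{\cL(u;z,t)+\cL(z,t;v)\}$ at intermediate times $t$. Its law is invariant under translations, reflections and the rescalings $\lambda^{-1}\cL(\lambda^2x,\lambda^3s;\lambda^2y,\lambda^3t)$. For $y<y'$, the difference $\cL(x,s;y',t)-\cL(x,s;y,t)$ is nondecreasing in $x$ \cite{DOV}.

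\item Let $\mathcal K=\cL+(x-y)^2/(t-s)$. For all $x,y$ and all times in $[-1,1]$ one has $|\mathcal K|\le N\log^2(2+|(x,y)|)$. For fixed $s,t$, the law of $\mathcal K$ is invariant under separate shifts of $x$ and $y$. Its oscillation over a given $y$-interval of length $\rho$ is $\sqrt\rho$ times a light variable \cite[Section 10]{DOV}.

\item The geodesic between two given points is a.s.\ unique. Limits of geodesics are geodesics, and a convergent sequence eventually agrees with its limit outside any given neighborhood of the endpoints. At a given time, only countably many points are interior to geodesics \cite{BGH}, \cite[Section 3]{DSV}.

\item Put $\cS(x,y)=\cL(x,0;y,1)$ and fix $x_0$. There is a parabolic Airy line ensemble $\cA$ with $\cA_1=\cS(x_0,\cdot)$ such that, for $x>x_0$, $\cS(x,y)$ is a function of $\cA$ on $(-\infty,y]$. For rational $x$ and real $y$ in a compact subset of $(x_0,\infty)$,
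\[
\cS(x,y)=\max_{j\le k}\{a_j(x)+\cA[(x_0,j)\to(y,1)]\}\qquad\text{for }k\ge k_0 .
\]
Here the bracket is a last-passage time across the lines, $k_0$ is a.s.\ finite and does not depend on $x,y$, and $a_j(x)$ is a function of $\cA$ on $(-\infty,x_0]$ \cite[Section 8]{DOV}, \cite[Section 3]{SV}. The ensemble has the Brownian Gibbs property. In particular, given everything else, $\cA_1$ on an interval stochastically dominates a Brownian bridge \cite{CH}. For compactly supported $h$, the increments of $\max_x\{h(x)+\cS(x,\cdot)\}$ are locally absolutely continuous with respect to Brownian motion of variance $2$ \cite{SV}.

\item Let $h,g$ be independent Brownian motions of variance $2$ on a compact interval. Seen from the maximizer $x_*$ of $h+g$ and rescaled diffusively from scale $r\to0$, they converge to $(B-R,-B-R)$. Here $B$ and $R$ are independent two-sided Brownian and Bessel-$3$ processes, and the limit is asymptotically independent of $(h,g)$. The pairs that maximize $h(x)+g(y)-(x-y)^2/(2r^{3/2})$ up to $O(\sqrt r)$ are within $O(r)$ of $x_*$ in probability. The convergence also holds for the profiles $h=\cL(0,0;\cdot,t)$ and $g=\cL(\cdot,t+r^{3/2};0,1)$, jointly with the piece of the geodesic between them, for $t$ in compact subsets of $(0,1)$. See \cite{DSV}.

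\item The variables $m^{-1/3}(T((0,0),(m,m))-4m)$ are light \cite{LR}. Fix two transversal segments of length $m^{2/3}$, at distance of order $m$ in a direction away from the axes. For large $\lambda$, with probability at least $1-e^{-c\lambda^3}$, every path between them with transversal deviation $\lambda m^{2/3}$ falls short of the mean passage time by $c\lambda^2m^{1/3}$ \cite[Proposition C.8]{BGZ}.
\end{enumerate}

\subsection{Line defects}

Let $\tau=0$ or $\tau=8^{-k}$. The \emph{grid} is $\tau\Z$, or $\R$ if $\tau=0$. A \emph{block} is an interval between consecutive grid times. A \emph{$\tau$-defect} is a random function $\cM$ on $\R^4_\uparrow$, coupled with $\cL$, with the following properties.
\begin{enumerate}[(D1)]
\item $\cM\ge\cL$ and $\cM(u;v)\ge\cM(u;z)+\cM(z;v)$. The composition law holds at grid times.
\item The restrictions of $(\cL,\cM)$ to nonoverlapping grid intervals are independent. The law of $(\cL,\cM)$ is invariant under grid time shifts.
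\item With the convention that $\cL$ at equal times is $0$ for equal points and $-\infty$ otherwise,
\[
\cM(u;v)=\cL(u;v)\vee\sup_{s<t}\{\cL(u;0,s)+\cM(0,s;0,t)+\cL(0,t;v)\}.
\]
\item Let the \emph{gain} $G(I)$ be the supremum of $\cM-\cL$ over pairs of points with times in $I$. The variables $|I|^{-1/3}G(I)$ are light, over grid intervals with $|I|\le1$.
\item Let $I$ be a grid interval of length $t$, and let $A\ge1$. For times in $I$, consider $(\cL,\cM)$ with both positions in $[-At^{2/3},At^{2/3}]$, and $\cL$ with both positions on the same side of $[-3At^{2/3},3At^{2/3}]$. The joint law of these two families is within $C\exp\{-A^c\}$ of the product law in total variation.
\end{enumerate}
A \emph{line defect} is a continuous $0$-defect. The \emph{growth rate} of a defect is
\[
\theta(\cM)=\lim_{t\to\infty}t^{-1}\E\cM(0,0;0,t).
\]
The definition allows $\cM$ to carry randomness beyond $\cL$.

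\section{Main results}\label{SRes}

\subsection{Classification of line defects}

\begin{thm}\label{TClass}
For each $\theta\in[0,\infty)$ there is a line defect $\cL^\theta$ with growth rate $\theta$. It is a measurable function of $\cL$, and every line defect with growth rate $\theta$ equals it a.s. Moreover:
\begin{enumerate}[\normalfont(a)]
\item $\cL^0=\cL$, and $\cL^\theta\le\cL^{\theta'}$ for $\theta\le\theta'$.
\item $\lambda^{-1}\cL^\theta(\lambda^2x,\lambda^3s;\lambda^2y,\lambda^3t)$ has the law of $\cL^{\lambda^2\theta}$.
\item $\theta t-Ct^{1/3}\le\E\cL^\theta(0,0;0,t)\le\theta t$ for an absolute constant $C$. In particular, the laws of the $\cL^\theta$ are distinct.
\end{enumerate}
\end{thm}

The proof also gives a construction. Join $(0,i\tau)$ to $(0,(i+1)\tau)$ by a shortcut of weight $\tau^{1/3}$, independently for each $i$ with a suitable probability $q(\tau)$, and let $\tau\to0$.

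\subsection{The scaling limit}

\begin{thm}\label{TLim}
Let the law of the diagonal weights depend on $n$ and satisfy \eqref{EAss}. If $2^{-4/3}n^{2/3}\Xi_n\to\theta\in[0,\infty)$, then
\[
(\cL_n,\cL_n')\longrightarrow(\cL,\cL^\theta)\quad\text{in law.}
\]
If $n^{2/3}\Xi_n\to\infty$, then $\cL'_n(0,0;0,1)\to\infty$ in probability.
\end{thm}

For the slow bond, $0<\Xi(\epsilon)\le4\epsilon/(1-\epsilon)$, where the lower bound is \cite{BSS}. So every $\theta$ occurs along some sequence with $\epsilon\to0$ and $n\to\infty$.

\subsection{Applications}

Let $F_\theta$ be the law of $\cL^\theta(0,0;0,1)$. Thus $F_0$ is the GUE Tracy--Widom law.

\begin{cor}\label{CApp}
\begin{enumerate}[\normalfont(a)]
\item $\cL_n'(0,0;0,1)$ converges in law to $F_0$ if and only if $n^{2/3}\Xi_n\to0$.
\item Start TASEP from the step configuration at a slow bond of rate $1-\epsilon$. Let $J_t$ count the jumps across that bond up to time $t$, and let $j(\epsilon)=1/(4+\Xi(\epsilon))$ be the maximal current. If $t\to\infty$, $\epsilon\to0$ and $2^{4/3}t^{2/3}(\frac14-j(\epsilon))\to\theta<\infty$, then $2^{4/3}t^{-1/3}(t/4-J_t)$ converges in law to $F_\theta$.
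\end{enumerate}
\end{cor}

\section{Proof of tightness}\label{SComp}

\begin{lem}\label{LGain}
Assume {\rm(D1)--(D3)}, and let $m(t)=\E\cM(0,0;0,t)$ and $G=G([0,t])$ for a grid time $t$. Then
\begin{gather}
m(t)\le\theta t\le\E G\le m(t)+Ct^{1/3},\label{EMean}\\
\P\{G>k(2\E G+J)\}\le2^{-k}+\P\{\text{some block in $[0,t]$ has gain}>J\}.\label{ETail}
\end{gather}
If $\tau=0$, the blocks can be taken arbitrarily short. The same bounds hold for $(\cL_n,\cL_n')$, with one diagonal site per block and $\theta=2^{-4/3}n^{2/3}\Xi$.
\end{lem}

\begin{proof}
The function $m$ is superadditive, and the gain is subadditive by (D1). This gives the first two inequalities. Let $Y$ be the supremum of $-\cL(0,s;0,s')$ over $0\le s\le s'\le t$. Then $\E Y\le Ct^{1/3}$ by (L2). On the lattice, the same bound follows from (L6) and superadditivity by splitting $[s,s']$ into dyadic intervals. By (D3) and (D1),
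\begin{equation}\label{EGline}
G=\sup_{0\le s<s'\le t}(\cM-\cL)(0,s;0,s')\le\cM(0,0;0,t)+3Y .
\end{equation}
This proves \eqref{EMean}. For \eqref{ETail}, stop at each first grid time when the gain since the previous stop exceeds $2\E G$. Each further stop occurs by time $t$ with conditional probability at most $1/2$. Now use subadditivity.
\end{proof}

Taking $k$ and $Jt^{-1/3}$ of order $\sqrt\lambda$, we see that (D4) follows from a bound on $m(1)$ and from (D4) for single blocks.

\begin{lem}\label{LComp}
Let $(\cL_n,\cM_n)$ be either lattice models with $n^{2/3}\Xi_n$ bounded, or $\tau_n$-defects with $\tau_n\to0$ and common constants in {\rm(D4)}. Then every subsequence has a further subsequence that converges in law, together with the gains and growth rates. The limit is continuous and satisfies {\rm(D1)--(D4)} with $\tau=0$. In the lattice case it is a line defect.
\end{lem}

\begin{proof}
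In both cases (D4) holds uniformly. So, on a bounded time range, all intervals of length $\delta$ have gain at most $\delta^{1/4}$ with probability tending to one as $n\to\infty$ and then $\delta\to0$. Up to this error, we may ignore the defect near both ends of a path. Then $\cM_n(u;v)$ becomes
\[
\max_{z,z'}\{\cL_n(u;z)+\cM_n(z;z')+\cL_n(z';v)\},
\]
where $z,z'$ have fixed times at distance about $\delta$ from those of $u,v$. By (L2) or (L6), and (D4), the maximizers are tight. This expression thus inherits the modulus of continuity of $\cL_n$, which gives compactness and continuity.

Tightness of maximizers also gives (D1) in the limit, and (D2) is clear. In (D3) and \eqref{EGline}, up to the same error, we may take all time differences to be at least $\delta$. So (D3) passes to the limit and the gains converge. The growth rates converge by \eqref{EMean} and uniform integrability.

For (D5), consider the four unperturbed lattice geodesics across $I$ with both endpoints at $\pm\frac32At^{2/3}$ or at $\pm\frac52At^{2/3}$. By (L6), each deviates by less than $At^{2/3}/3$, except with probability $Ce^{-cA^3}$. They then avoid the defect, so by uniqueness of geodesics they cannot be crossed twice. On this event the two families in (D5) agree with functions of disjoint sets of weights. Total variation distance is lower semicontinuous under weak limits.
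\end{proof}

\section{Bounds for geodesics near the line}\label{SEst}

\subsection{Smoothing in total variation}

A function $h$ is \emph{supported} in a set if it equals $-\infty$ outside it.

\begin{lem}\label{LTV}
Let $h,h'$ be supported in $[-A,A]$, with $h-\eta\le h'\le h+\eta$. Consider the laws of $\sup_x\{h(x)+\cS(x,\cdot)\}$ and $\sup_x\{h'(x)+\cS(x,\cdot)\}$ on $[-A,A]$. Their total variation distance tends to zero with $\eta$, uniformly in $h,h'$.
\end{lem}

\begin{proof}
By approximation, we may assume that the support consists of finitely many rationals. Apply (L4) with $x_0=-A-1$, and fix $k$ such that $\P\{k_0>k\}$ is small. Condition on $\cA$ up to $x_0$. The increments of the top $k$ lines on $[x_0,A]$ then have a density $f$ with respect to independent Brownian motions $B_1,\dots,B_k$. The maximum over $j\le k$ is the top coordinate $Y_1$ of the system in which $Y_j$ is driven by $B_j$ and reflected upward off $Y_{j+1}$. The initial values for $h$ and $h'$ differ by at most $\eta$.

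Couple the two systems in the order $j=k,\dots,1$. At stage $j$, let $B_j'$ have the opposite increments to $B_j$ until $Y_j'=Y_j$. Otherwise use equal increments. During stage $j$ the two coordinates have a common barrier, so the upper one moves freely until they meet. The stage therefore ends before a Brownian motion covers half the gap in a prescribed direction.

By induction, all gaps and stage lengths tend to zero in probability with $\eta$. Hence $B'-B\to0$ uniformly, and $Y_1=Y_1'$ on $[-A,A]$ with probability tending to one. Finally, $B$ and $B'$ have the same law, so approximating $f$ in $L^1$ by continuous functions gives $\E|f(B)-f(B')|\to0$.
\end{proof}

\subsection{Boundary data and weights}

Boundary \emph{data} are a pair $d=(h,g)$ of upper semicontinuous functions, placed at times $-1$ and $1$. Their \emph{value} is $\sup_{x,y}\{h(x)+\cM(x,-1;y,1)+g(y)\}$. For a scale $r<1$, the evolved data $d_r=(h_r,g_r)$ are
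\begin{align*}
h_r(x)&=r^{-1/2}\sup_y\{h(y)+\cM(y,-1;rx,-r^{3/2})\},\\
g_r(x)&=r^{-1/2}\sup_y\{\cM(rx,r^{3/2};y,1)+g(y)\}.
\end{align*}
By (D1) and (D2), $d_r$ is a Markov chain as $r$ decreases. Write $d^A$ for the data restricted to $[-A,A]$. Put
\[
S=h(0)+g(0),\qquad Q(x,y)=h(x)+g(y)-S-(x-y)^2/2 .
\]
Three numbers describe the data.
\begin{itemize}
\item The \emph{slope} $H$ is the least $H\ge1$ such that $h(x)-h(0)$ and $g(x)-g(0)$ are at most $H(1+|x|)$ for all $x$.
\item The \emph{deficit} of the origin is $D=\sup Q$.
\item The \emph{range} $X$ is the least $X\ge H$ such that $Q(x,y)\le-|(x,y)|^\beta$ whenever $|(x,y)|>X$.
\end{itemize}
The small constant $\beta$ is fixed in the proof of Proposition \ref{PEst}. Note that $D\le4X^2$. We write $S_r,H_r,D_r,X_r$ for the quantities of $d_r$. Our weights are
\[
W=H^3(1+D/H^2)^{-3},\qquad W^+=(H^2+D)^{1/2}\,W=H^4(1+D/H^2)^{-5/2}.
\]

When evolving to scale $r$, call the defect \emph{$\eta$-weak} if $\tau\le\eta r^{3/2}$ and $\E G(I)\le\eta|I|^{1/3}$ for all grid intervals $I\subset[-1,1]$ with $|I|\ge r^{3/2}$. By (D4), higher moments of the gains are then small too. Constants below depend on those in (D4) and (D5). This section does not use time stationarity, so it also applies when the defect is switched off during part of the time.

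\begin{lem}\label{LBasic}
Let $G=G([-1,1])$.
\begin{enumerate}[\normalfont(a)]
\item $|\sqrt rS_r-S|\le C(H^2+N^2)$ and $\sqrt rD_r\ge D-C(H^2+N^2)$.
\item $\|H_r\|_k\le C_k(1+\sqrt rH+\|G\|_k/\sqrt r)$.
\item $X_r\le(X+N)^C/r$. For data supported in $[-A,A]$, also $X_r\le(A+N)^C/r$.
\item If an $\cM$-path that touches the line does at least as well as the unperturbed value, then $D\le C(H^2+N^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
By (D4), the uniform bound in (L2) also holds for $\cM$. So a path that touches the line has total value at most $S+C(H^2+N^2)$. The path from $0$ to $0$ has value at least $S-CN$. The straight route between maximizers of $Q$ has value at least $S+D-N$, where $N$ is light uniformly in $d$ by the shift invariance in (L2). This proves (a) and (d).

For (b) it suffices to treat $\cM=\cL$. Let $\hat h$ be the evolved profile before rescaling. Its maximizer $y$ at $x$ satisfies $|y|\le C(H+N+|x|)$. For $1\le|x|\le H+N$, using the same $y$ at the origin gives $\hat h(x)-\hat h(0)\le C(H+N^2)|x|$. For larger $|x|$, this bound follows directly from the definition of $H$. On $[-1,1]$, by (L1), the increments of $\hat h$ lie between those from the point sources $\pm2^jH$, where $2^j\le CN$. Apply the oscillation bound of (L2) on the intervals $[-2^kr,2^kr]$ and sum over $j$ and $k$.

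For (c), let a pair at distance $m$ be reached from an initial pair at distance $m'$. Relative to $S$, its value is at most $Q$ at the initial pair, minus $c(m-m')_+^2$, plus $CN\log^2(2+m+m')$. Here $Q\le-m'^\beta$ if $m'>X$, and $Q\le4X^2$ always. For $m\ge(X+N)^C$, the value relative to the evolved origin is therefore below $-\frac34m^\beta$. The definition of $X_r$ only requires $-r^{1/2-\beta}m^\beta$. Compactly supported data give parabolic decay directly.
\end{proof}

Let $\mathcal W$ be $W$ or $W^+$. Parts (a) and (b) give
\begin{equation}\label{ECrude}
\|\mathcal W(d_r)\|_2\le Cr^{-C}\mathcal W(d).
\end{equation}
For each $r$ they also give an $M(r)$ such that, for sufficiently weak defects,
\begin{equation}\label{EOff}
\|\mathcal W(d_r)\|_2\le Cr^{5/4}\mathcal W(d)\qquad\text{if }H+D\ge M(r).
\end{equation}
Indeed, if $D\le C_1H^2$, then $H$ is large, and we bound $\mathcal W(d_r)$ by a power of $H_r$, which has order $\sqrt rH$. If $D>C_1H^2$ with $C_1$ large, then $D_r\ge D/(2\sqrt r)$ outside an event of probability $C\exp\{-D^c\}$.

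\subsection{The probability that the origin is nearly optimal}

\begin{lem}\label{LNear}
If $\cM=\cL$ and $H\le M$, then $\E[W^+(d_r)(1+|\sqrt rS_r-S|)]\le C(M)\,r$ for all $r$.
\end{lem}

\begin{proof}
Let $f$ be the sum of the two evolved profiles before rescaling. First take data supported in $[-A,A]$, with $A\ge1$. Let $\rho\le1/2$, and let $Y\ge0$ be a function of the two sheets on $[-A,A]\times[-\rho,\rho]$. We claim that
\begin{equation}\label{ENear}
\E\big[Y;\ f\le f(0)+\sqrt\rho\text{ on }[-1,1]\big]\le CA^4\rho\,\|Y\|_2 .
\end{equation}
Let $\xi$ be $\sqrt\rho$ plus the oscillation of $f$ on $[-\rho,\rho]$. Apply (L4) to both sheets with $x_0=-A-1$, and condition on everything except the two top lines on $(\rho,1)$. This determines $Y$, $\xi$ and $f$ on $[-1,\rho]$. By (L1), the event forces the sum of the top lines to rise by at most $\xi$ on $[\rho,1]$. By comparison with a bridge, this has probability at most $C\xi(\xi+|\Delta_+|)$, where $\Delta_+$ is the total increment of that sum.

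Now use the mirror image of this argument, with $x_0=A+1$, on $(-1,-\rho)$. The second conditioning determines $Y$, $\xi$ and $\Delta_+$. So the left side of \eqref{ENear} is at most $C\E[Y\xi^2(\xi+|\Delta_+|)(\xi+|\Delta_-|)]$, and (L1)--(L2) give the claim.

For general data with $H\le M$, split according to the least dyadic $A$ such that the maximizers for all points of $[-\rho,\rho]$ lie in $[-A,A]$. Passing to $d^A$ then preserves $f$ on $[-\rho,\rho]$ and can only lower it elsewhere. For $A>1$, the data $d^A$ have a maximizer outside $[-A/2,A/2]$. This event has probability at most $C\exp\{-A^c\}$ and can be included in $Y$.

If $H_r\ge u$, then for some $k\ge0$ a profile rises by $cu2^k\sqrt r$ on $[-2^kr,2^kr]$. By the proof of Lemma \ref{LBasic}(b), this has probability at most $C\exp\{-(u2^{k/2})^c\}$ if $2^kr\le1$. All larger $k$ together have probability at most $C\exp\{-(u/\sqrt r)^c\}$. Apply \eqref{ENear} with $\rho=v^22^kr$, or drop the event if $\rho>1/2$. Summing over $A$ and $k$ gives, for $u,v,z\ge1$,
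\[
\P\{H_r\ge u,\ D_r\le v,\ 1+|\sqrt rS_r-S|\ge z\}\le Crv^2\exp\{-u^c-z^c\}.
\]
Sum over dyadic $u,v,z$, using $5/2>2$.
\end{proof}

\subsection{Iteration across scales}

Part (b) of the next result says that the value at a nearly optimal origin is spread out. Part (c) says that such an origin rarely has a distant rival.

\begin{prop}\label{PEst}
There are $C,c,\beta,\kappa>0$ such that, for every small $\iota>0$ and all sufficiently weak defects, the following hold.
\begin{enumerate}[\normalfont(a)]
\item $\E W(d_r)\le Cr^{1-\iota}W(d)$ and $\E W^+(d_r)\le Cr^{1-\iota}W(d)+Cr^{1+c}W^+(d)$. If $\cM=\cL$, one can take $\iota=0$.
\item $\P\{H_r^2+D_r+|S_r-a|\le\lambda\}\le C\lambda^Cr^{1+c}W(d)$ for all $a\in\R$ and $\lambda\ge1$.
\item $\E[W(d_r)X_r^{2\kappa}]\le Cr^{1-\iota}W(d)$ if $r\le X^{-C}$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Fix a small scale $r_1$, and let $\mathcal C=\{H+D\le M(r_1)\}$. Off $\mathcal C$, by \eqref{EOff}, a step of ratio $r_1$ multiplies the mean of either weight by at most $r_1^{1+c}$. As $W$ is bounded below on $\mathcal C$, the chain first enters $\mathcal C$ at step $k$ with probability at most $Cr_1^{(1+c)k}W(d)$. Let $u(r)$ be the supremum of $\rho^{-1}\E W^+(d_\rho)$ over $\rho\ge r$, data in $\mathcal C$ and $\eta$-weak defects. Decomposing at the first entrance gives
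\begin{equation}\label{EEnt}
\E\mathcal W(d_r)\le Cr\,u(r)W(d)+Cr^{1+c}\mathcal W(d).
\end{equation}
For $\cM=\cL$, the supremum is bounded by Lemma \ref{LNear}.

A gain of at most $\sqrt r$ changes the weights of $d_r$ by a bounded factor. Larger gains are handled by \eqref{ECrude} and the Cauchy--Schwarz inequality. So for any $r_2$ we have $u(r_2)\le C$ once $\eta$ is small, with $C$ independent of $r_2$. A step of ratio $r_2$ followed by \eqref{EEnt} gives $u(r)\le Cu(r/r_2)$. For small $r_2$, this yields $u(r)\le Cr^{-\iota}$.

(b) Let $U$ be the distance from $S$ to the target level, in the units of the current scale. Put $\widetilde W=W(1+U/H^2)^{-1/10}$. By Lemma \ref{LBasic}(a),
\[
(1+U_r/H_r^2)^{-1}\le CN^2(1+H_r/H)^2(1+U/H^2)^{-1}.
\]
So, by \eqref{EOff}, the step off $\mathcal C$ also contracts $\widetilde W$ by $r_1^{1+c}$, if $r_1$ was chosen small. It remains to find one scale $r$ with $\E\widetilde W(d_r)\le\frac12r\widetilde W(d)$ on $\mathcal C$; iterating the two steps then proves (b). As in (a), it suffices to show for $\cM=\cL$ that this ratio is $o(r)$, uniformly on $\mathcal C$ and in $U$.

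Fix a small $\zeta$. By Lemma \ref{LNear}, the event $\sqrt rU_r>\zeta(1+U)$ contributes $O(r^{1+1/20})$ to the ratio. If $U$ is large, its complement forces $|\sqrt rS_r-S|\ge U/2$, and so contributes $O(rU^{-9/10})$.

Now let $U$ be bounded. At a cost that is an arbitrarily small multiple of $r$, we may bound $H_r$, $D_r$ and $H_{1/4}$ by constants, using (a). At a similar cost we may restrict $d_{1/4}$ to a fixed interval, as in Lemma \ref{LNear}. We must then bound the probability that the event in \eqref{ENear} holds with $\rho=O(r)$, while $f(0)$ is within $O(\zeta)$ of a given level $a$. Given the restricted data, this probability is $r\phi(a)$, where $\phi\le C$ and $\int\phi\le C\zeta$ by \eqref{ENear}. Shifting $a$ amounts to adding a constant to $h$. By Lemma \ref{LTV}, applied between scales $1$ and $1/4$, the functions $a\mapsto\E\phi(a)$ are equicontinuous, uniformly in $r$ and $\zeta$. Hence they tend to zero uniformly as $\zeta\to0$.

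(c) Call a pair a \emph{rival} if it violates the inequality that defines $X_r$. We measure its position in the original coordinates. We first show that
\begin{equation}\label{ERival}
\E[W(d_r);\text{ there is a rival with }1\le|(x,y)|\le r^{-\beta}]\le Cr^{1+\beta/3}W^+(d).
\end{equation}
Let $\rho=r^{1/2}$. Call data \emph{tame} if $H^2+D\le r^{-\beta}$. Other data satisfy $W\le r^{\beta/2}W^+$. So, by (a), we may assume that $d$, $d_\rho$ and $d_r$ are tame. By \eqref{ECrude}, we may also assume that $N\le r^{-\beta}$.

The profiles now vary by at most $r^{-C\beta}$ on $[-2r^{-\beta},2r^{-\beta}]$. So, between scales $\rho$ and $r$, optimal paths to $[-r^{-\beta},r^{-\beta}]$ move by $o(1)$. Also, the two coordinates of a rival differ by $o(1)$. Let $a$ be the maximum of $S_r+Q_r$ over pairs with $1\le|(x,y)|\le r^{-\beta}$ and $|x-y|\le1/10$. Given $d_\rho$, it is determined by $\cL$ on the two sides of $[-1/3,1/3]$. A rival, together with tameness of $d_r$, forces $|S_r-a|\le r^{-2\beta}$.

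Next restrict $d_\rho$ to $[-1/20,1/20]$. This preserves $S_r$ and does not increase $H_r$ or $D_r$. The three quantities are then determined by $\cM$ in $[-1/10,1/10]$. By (D5), we may treat $a$ as independent of them, with an error smaller than every power of $r$. Use (a) down to scale $\rho$, and (b) from $\rho$ to $r$. The remaining part of \eqref{ERival} is at most
\[
Cr^{-C\beta}\rho^{1-\iota}(r/\rho)^{1+c}W(d).
\]
The exponents $C$ and $c$ here do not depend on $\beta$. So \eqref{ERival} holds for small $\beta$.

Apply \eqref{ERival}, starting from each scale $\rho\in[r,1]$, to the rivals at distance comparable to $\rho$. Rivals beyond $r^{-\beta}$ are negligible by Lemma \ref{LBasic}(c), because $r\le X^{-C}$. With $\kappa=\beta/30$, the left side of (c) is thus at most
\[
C\sum_\rho(r/\rho)^{1+\beta/3-2\kappa}\,\E W^+(d_\rho)\le Cr^{1-\iota}W(d)+Cr^{1+\beta/4}W^+(d).
\]
Finally, $W^+\le3XW$.
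\end{proof}

From now on, $V=WX^\kappa$.

\section{Proportionality of local modifications}\label{SCon}

Fix a scale $w<1$. We consider two kinds of observables $\Phi$.

For the first kind, one block in $[-w^{3/2},w^{3/2}]$ has several versions. Each satisfies (D3), and its gain is $\sqrt w$ times a light variable. Let $\Delta_1$ and $\Delta_2$ be the changes of the value caused by two given switches between versions. For $v\in\R^2$, put $\Phi^v=w^{-1/2}(v_1\Delta_1+v_2\Delta_2)$.

For the second kind, $\cM=\cL$ and $\Phi=(f\chi_A)(d_w)$. Here $f$ is a bounded function of the increments of the data on $[-A,A]$, and
\[
\chi_A=\min\Big\{1,\ D-\sup_{|(x,y)|>A}Q(x,y)\Big\}.
\]
The cutoff $\chi_A$ is Lipschitz for the uniform norm. It equals $1$ if $X\le A$, and it vanishes unless $Q$ is maximized in $[-A,A]^2$. In particular, $\chi_A\le C(A)W$.

In both cases write $F_\rho(d_\rho)=\E[\Phi\mid d_\rho]$. For the first kind, Lemma \ref{LBasic}(d) gives
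\begin{equation}\label{EStart}
|F^v_w|\le C|v|\,W .
\end{equation}

\subsection{Locality and continuity}

The errors in the next lemma are proportional to the size of the conditional expectations. This is what will allow an iteration.

\begin{lem}\label{LLoc}
Suppose that $|F_\rho|\le a\rho^{-2}V$ for $w\le\rho\le1$, and that $|\Phi|\le aw^{-2}N$. Let $\delta>0$.
\begin{enumerate}[\normalfont(a)]
\item If $X\le M$ and $A\ge A(M,\delta)$, then $|F_1(d)-F_1(d^A)|\le\delta a$.
\item For data supported in $[-A,A]$, one has $|F_1|\le C(A)a$. There is $\eta=\eta(A,\delta)$ such that $|F_1(d)-F_1(d')|\le\delta a$ if $d,d'$ are such data at uniform distance at most $\eta$ and the defect is $\eta$-weak.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let layer $k$ consist of the times between scales $4^{1-k}$ and $4^{-k}$. Count the innermost time interval, with all its versions, as the last layer. Let $N_k$ be the constant of (L2) for $\cM$ in layer $k$, in the units of that layer. Call the layer bad if $N_k>A^{\beta/2}2^{k/2}$.

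If no layer is bad, then (L2) holds across all the layers with constant $CA^{\beta/2}$. As in Lemma \ref{LBasic}(c), the data outside $[-A,A]$ then do not affect $\Phi$. If $k$ is the first bad layer, condition on the layers up to $k$. For each of $d$ and $d^A$, the hypothesis and Lemma \ref{LBasic}(c) bound the conditional expectation by $a(4^k(A+N_k))^C$. The resulting sum over $k$ is $o(a)$ as $A\to\infty$.

(b) The first bound follows from Lemma \ref{LBasic}(c) with $r=1/4$. For the second, by (a) at scale $1/4$, it suffices to couple $d_{1/4}$ and $d'_{1/4}$ so that they agree on a given compact interval with high probability. We treat $h$, as $g$ is symmetric.

By (L3) and translation invariance, a.s.\ the point $(0,-1/2)$ is interior to no geodesic. By compactness, there is a $\zeta>0$ such that, with high probability, every relevant path within $\zeta$ of being $\cL$-optimal avoids $[-\zeta,\zeta]$ at time $-1/2$. For a weak defect this applies to the $\cM$-geodesics. They also stay in a fixed compact set with high probability.

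Take a grid length $\sigma$ that is small compared with $\zeta^2$. Use the same noise for $h$ and $h'$, except during $[-1/2-\sigma,-1/2]$. There use Lemma \ref{LTV} to couple the unperturbed evolutions so that they agree on a large interval. In that short time, a path that touches the line and ends outside $[-\zeta,\zeta]$ loses about $\zeta^2/\sigma$. By (D3), the perturbed profiles therefore agree outside $[-\zeta,\zeta]$ with high probability. This is all that the geodesics see.
\end{proof}

\subsection{The local limit in the landscape}

\begin{lem}\label{LLim}
Let $\cM=\cL$. For each $A$ there is a probability measure $\Pi_A$ on increments over $[-A,A]$ such that
\[
\E[(f\chi_A)(d_r)]=\Pi_A(f)\,\E\chi_A(d_r)+o(r)\qquad\text{as }r\to0 .
\]
This is uniform over data with $X\le M$, and over $f$ with given bounds on its supremum and Lipschitz constant.
\end{lem}

\begin{proof}
By Proposition \ref{PEst}(a), Lemma \ref{LLoc} applies with $w=r$ and $a=Cr$. So we may assume that $d$ has compact support. A small translation changes $d_{1/4}$ only slightly on compact sets. By Lemma \ref{LLoc} at scale $1/4$, translating $d$ by at most $\zeta=\zeta(\delta)$ changes the left side by at most $\delta r$.

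Average over these translations. The integrand vanishes unless the translated origin is within $Ar$ of the maximizing pair. The average is therefore $r/(2\zeta)$ times the expectation of a bounded functional of the rescaled profiles around that pair, on the event $|x_*|\le\zeta+o(1)$.

For Brownian profiles, (L5) shows that this expectation tends to $\P\{|x_*|\le\zeta\}\,\Pi(f\chi_A)$. Here $\Pi$ is the law of $(B-R,-B-R)$, translated by a Lebesgue-distributed amount. Because of the asymptotic independence in (L5), the same holds for absolutely continuous laws, uniformly over totally bounded sets of densities. Our profiles are absolutely continuous by (L4). Their laws are totally bounded in total variation: they are tight after half of the evolution, and Lemma \ref{LTV} applies to the other half. Put $\Pi_A(f)=\Pi(f\chi_A)/\Pi(\chi_A)$.
\end{proof}

\subsection{The contraction}

\begin{prop}\label{PCon}
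There are $C,c_0>0$ such that, for every sufficiently weak defect and every $w$, some unit vector $v$ satisfies $|F_1^v(d)|\le Cw^{1+c_0}V(d)$ for all $d$.
\end{prop}

\begin{proof}
For a small $\nu>0$ and a scale $r\ge w$, define a norm on $\R^2$ by
\[
[v]_r=\max\Big\{(w/r)^\nu|v|,\ \max_{w\le\rho\le r}(\rho/r)^\nu\,\frac\rho w\,\sup_d\frac{|F^v_\rho(d)|}{V(d)}\Big\}.
\]
Let $K$ be a large power of $4$, and take $\iota$ with $K^{2\iota}\le2$. For $r<\rho\le K^2r$, evolve from scale $\rho$ to scale $\min\{r,\rho X^{-C}\}$ and use Proposition \ref{PEst}(c). If that scale is below $w$, use \eqref{EStart} and Proposition \ref{PEst}(a) instead. Either way we lose a factor $X^{C(\nu+\iota)}$. So, for small $\nu$ and $\iota$,
\begin{equation}\label{EGrow}
(\rho/w)|F^v_\rho(d)|\le C_*X^{-\kappa/2}\,[v]_r\,V(d),
\end{equation}
with $C_*\ge1$ independent of $K$. In particular, $[v]_{K^2r}\le C_*[v]_r$.

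Put $\lambda=1/(8C_*)$, and define $\nu$ by $K^{-\nu}C_*=\lambda$. We claim that, for each $r\ge4w$,
\begin{equation}\label{ELine}
[v]_{K^2r}\le\lambda[v]_r\quad\text{for all $v$ on some line through the origin.}
\end{equation}
The terms with $\rho\le Kr$ are covered by the choice of $\nu$. By \eqref{EGrow}, so are data with $X>M$, for a large $M$. Consider then $Kr\le\rho\le K^2r$ and $X\le M$. Let $d'$ be the data evolved from scale $\rho$ to scale $r$, and put $a=(w/r)[v]_r$. We must show that $|\E F^v_r(d')|\le\delta a\,r/\rho$ for a given $\delta=\delta(M,\lambda)$.

Let $f(d)=F^v_r(d^A)$. We first replace $F^v_r$ by $f\chi_A$. Both are bounded by $aV$, since $V(d^A)\le V(d)$ when $\chi_A>0$. By Proposition \ref{PEst}(c), data with range above $M'$ therefore contribute at most $C(M)M'^{-\kappa}a\,r/\rho$. The remaining data have probability at most $C(M,M')r/\rho$, and Lemma \ref{LLoc}(a) applies to them. Choose $M'$ large and then $A$ large.

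Take $v$ on a line where the linear functional $v\mapsto\Pi_A(f)$ vanishes. By Lemma \ref{LLoc}(b) and inf-convolution, $f/a$ is approximated to any given accuracy by a bounded Lipschitz function. Its bounds depend only on $A$ and that accuracy. For the unperturbed evolution, Lemma \ref{LLim} now gives the required bound once $K$ is large. With $K$ fixed, the defect changes $d'$ by arbitrarily little in the uniform norm if it is weak enough. This proves \eqref{ELine}.

Let $v_1$ be a vector on this line with $[v_1]_r=1$. Let $v_2$ maximize $|\det(v_1,v_2)|$ in the unit ball of $[\cdot]_r$. That ball has area at most $4|\det(v_1,v_2)|$. The unit ball of $[\cdot]_{K^2r}$ contains $\pm v_1/\lambda$ and $\pm v_2/C_*$, so its area is at least four times as large. After $k$ steps, some Euclidean unit vector has norm at most $C2^{-k}$. The proposition follows with $c_0=\log2/\log K^2$.
\end{proof}

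\section{Proofs of the main results}\label{SPf}

\subsection{Defects are weak on small scales}

\begin{lem}\label{LRig}
Let $\cM$ be continuous and satisfy {\rm(D1)--(D4)} with $\tau=0$. Suppose that a.s., for a dense set of $(x,y)$, $\cM$ is additive at all $8$-adic times along an $\cL$-geodesic from $(x,0)$ to $(y,1)$. Then $\cM(\cdot,0;\cdot,1)=\cL(\cdot,0;\cdot,1)$ a.s.
\end{lem}

\begin{proof}
Fix $x\ne0$, and let $\phi(y)=(\cM-\cL)(x,0;y,1)$. By the ordering of geodesics, the geodesic to $(y,1)$ is unique for all but countably many $y$. By continuity, $\cM$ is additive along each unique geodesic.

Let $y\ne0$ be a point of uniqueness. By (L3), the geodesics to nearby points agree with its geodesic except for a short final piece away from the line. By (D3), (D4) and (L2), such pieces have no gain. So $\phi$ is locally constant on a set with countable complement. It thus takes countably many values, and being continuous, it is constant.

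If $xy>0$, touching the line costs at least $4xy$ in the parabolic term. By (D3) and (L2), $\phi(y)=0$ when $xy$ is large.
\end{proof}

\begin{prop}\label{PWeak}
For each $\eta>0$ there is $K_0$, depending only on $\eta$ and the constants in {\rm(D4)}, such that $\E G(I)\le\eta|I|^{1/3}$ for all grid intervals with $K_0\tau\le|I|\le1/K_0$.
\end{prop}

\begin{proof}
Let $g_k=2^k\|G([0,8^{-k}])\|_2$. Let $\gamma^z$ be the $\cL$-geodesic from $(z,0)$ to $(z,1)$. For $k\ge1$ with $8^{-k}\ge\tau$, put
\[
\Gamma_k=\int_{-1}^1\sum_{[s,t]}\E\,(\cM-\cL)(\gamma^z_s,s;\gamma^z_t,t)\,dz ,
\]
summing over the $8$-adic intervals of length $8^{-k}$ in $[1/8,7/8]$. Since $\cL$ is additive along $\gamma^z$ and $\cM$ is superadditive, $\Gamma_k$ is nonincreasing in $k$. By Lemma \ref{LBasic}(d), the Cauchy--Schwarz inequality and Proposition \ref{PEst}(a) for $\cL$, each summand is at most $C2^{-k}g_k\cdot4^{-k}$. Thus
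\begin{equation}\label{EGam}
0\le\Gamma_k\le Cg_k\le C .
\end{equation}
We claim that for each $\eta$ there are $m$ and $\delta$ such that
\begin{equation}\label{EImp}
k\ge m,\quad8^{-k-m}\ge\tau,\quad\Gamma_k-\Gamma_{k+m}\le\delta\qquad\Longrightarrow\qquad g_k\le\eta .
\end{equation}
Otherwise take counterexamples with $m\to\infty$ and $\delta\to0$, and rescale time $8^{-k}$ to $1$. By Lemma \ref{LComp}, a subsequence has a limit $\cM$ with nonzero gain.

The difference $\Gamma_k-\Gamma_{k+m}$ is a sum of nonnegative terms, one for each interval of length $8^{-k}$. Each measures the failure of additivity of $\cM$ along the geodesic in that interval. The profiles at the two ends of the interval are independent of the noise inside it, and in law $z$ translates them. By (L5) and Fatou's lemma, the limit $\cM$ is a.s.\ additive at $8$-adic times along the geodesic selected by independent data $(B-R,-B-R)(\cdot-z)$, for a.e.\ $z$.

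Given the noise, the endpoints of this geodesic have full support: let $B$ have a high narrow peak at $x$ and a deep narrow well at $y$. So Lemma \ref{LRig} shows that there is no gain between times $0$ and $1$. The same argument at level $k+j$ applies to every $8$-adic interval. By composition and continuity, $\cM=\cL$. This contradiction proves \eqref{EImp}.

Given $\eta$, take $m,\delta$ as in \eqref{EImp}. Apply \eqref{EImp} again with $\delta/C$ in place of $\eta$. By \eqref{EGam} and the pigeonhole principle, we find a bounded $k_1$ with $g_{k_1}\le\delta/C$. Then $\Gamma_k\le\delta$ for all $k\ge k_1$. So $g_k\le\eta$ whenever $k\ge\max\{k_1,m\}$ and $8^{-k-m}\ge\tau$. A general grid interval is a union of $8$-adic intervals, at most $14$ of each length. Subadditivity and (D4) finish the proof.
\end{proof}

\subsection{Approximation by shortcuts}

Let $\cL'$ be a line defect and $\tau=8^{-k}$. Independently of everything, declare each block \emph{active} with probability $p$, and give it a \emph{shortcut} with probability $q$. Use common uniform variables for all $p,q$. Let $\cM^{p,q}(u;v)$ be the supremum of the weights of finite chains from $u$ to $v$, with three types of links:
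\begin{itemize}
\item any two points in increasing time order, with weight $\cL$;
\item two points of the line in the same active block, with weight $\cL'$;
\item the two ends, on the line, of a block with a shortcut, with weight $\tau^{1/3}$.
\end{itemize}
Then $\cM^{p,q}$ satisfies (D1)--(D3) and (D5), and it satisfies (D4) for single blocks. At grid times, $\cM^{1,0}=\cL'$. The metric $\cM^{0,q}$ does not involve $\cL'$ and is nondecreasing in $q$.

\begin{prop}\label{PApp}
Let $\mathcal U\subset\R^4_\uparrow$ be a finite set with $8$-adic times. There is $q=q(\tau)$ such that $\cM^{0,q}\to\cL'$ in probability on $\mathcal U$ as $\tau\to0$.
\end{prop}

\begin{proof}
Assume that $(0,-1;0,2)\in\mathcal U$. Fix a small $8$-adic $\delta$. For $u\in\mathcal U$, let $M_u^{p,q}$ be the value of $\cM^{p,q}(u)$ when the defect is ignored within time $\delta$ of the two endpoints.

The polynomial $\mu(p,q)=\sum_u\E M_u^{p,q}$ is nondecreasing in both variables. Also, $\mu(p,1)\ge\tau^{-2/3}-C$. So, for small $\tau$, the equation $\mu(p,q)=\mu(1,0)$ defines a continuous monotone curve from $(1,0)$ to a point $(0,q)$. Its length is at most $2$. Along it, $\E\cM^{p,q}(0,0;0,1)$ is bounded. By Lemma \ref{LGain}, (D4) holds uniformly along the curve and in $\tau,\delta$. In particular, ignoring the ends changes the values by $O(\delta^{1/3})$.

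Fix $\iota<\min\{c_0/2,1/8\}$. Let $w$ be a large constant multiple of $\tau^{2/3}$, and let $\rho=w^{1/2}$. By Proposition \ref{PWeak}, the defect is as weak as required between $w$ and some fixed small scale. Let $\Delta_{1,i}$ and $\Delta_{2,i}$ be the increases of $M_u$ when block $i$ is made active, or is given a shortcut. Let $d^i_r$ be the boundary data of $M_u$ at scale $r$ around that block. At the fixed scale, their range is light by (L2). So Proposition \ref{PEst} and \eqref{EStart} give
\begin{equation}\label{EBlock}
\E\Delta_{j,i}\le C\tau w^{-\iota},\qquad\E V(d^i_\rho)\le C\rho^{1-\iota}.
\end{equation}
The blocks within time $\rho^{3/2}$ of an ignored end thus contribute $o(1)$ to all the sums below. We omit them.

Let $Y_{j,i}=\E[\Delta_{j,i}\mid d^i_\rho]\ge0$. Apply Proposition \ref{PCon} between the scales $\rho$ and $w$. By stationarity, one unit vector $v=v(p,q)$ serves for all $u$ and $i$, and
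\begin{equation}\label{EProp}
\sum_{u,i}\E|v_1Y_{1,i}+v_2Y_{2,i}|\le C\tau^{-1}\sqrt w\,(w/\rho)^{1+c_0}\rho^{1-\iota}=o(1).
\end{equation}
Let $(\dot p,\dot q)$ be the unit tangent of the curve. Suppose that $|v_1|\ge1/2$; the other case is symmetric. By \eqref{EProp}, $\dot pY_{1,i}+\dot qY_{2,i}$ equals $(\dot q-\dot pv_2/v_1)Y_{2,i}$, up to errors of total mean $o(1)$. These terms all have the same sign. Their means sum to $o(1)$ because $\mu$ is constant on the curve. Therefore
\begin{equation}\label{ETan}
\sum_{u,i}\E|\dot pY_{1,i}+\dot qY_{2,i}|=o(1).
\end{equation}

Let $Z=M_u^{p,q}-M_u^{1,0}$ and $\psi(z)=\sqrt{1+z^2}-1$. Define $Z_i$ like $Z$, but replace both metrics by $-(x-y)^2/(t-s)$ across the time interval of scale $\rho$ around block $i$. Then $Z_i$ depends only on the noise outside that interval. By (L2) and (D4), $|Z-Z_i|\le\rho^{1/4}$ for every state of block $i$, outside an event of probability smaller than every power of $w$. Russo's formula and \eqref{EBlock} show that the derivative of $\E\psi(Z)$ along the curve is
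\[
\sum_i\E[\psi'(Z_i)(\dot pY_{1,i}+\dot qY_{2,i})]+O(\rho^{1/4}w^{-\iota})+o(1).
\]
By \eqref{ETan}, this is $o(1)$ uniformly along the curve. Since $Z=0$ at $(1,0)$, we get $Z\to0$ in probability at $(0,q)$. Finally, let $\delta\to0$ slowly.
\end{proof}

\subsection{Proofs of the theorems and the corollary}

\begin{proof}[Proof of Theorem \ref{TClass}]
Existence follows from Lemma \ref{LComp} and the remark after Theorem \ref{TLim}.

Couple two line defects conditionally independently given $\cL$. By Proposition \ref{PApp}, on any finite set both are limits of members of the ordered family $\cM^{0,q}$. Pass to subsequences and exhaust a countable dense set. It follows that one of the two defects is a.s.\ at most the other. Two copies of one defect have equal means, so they coincide. Thus every line defect is a function of $\cL$.

Let $\cM$ and $\cM'$ have the same growth rate $\theta>0$. The rescaling $\cM_\lambda$ in (b) is a line defect with growth rate $\lambda^2\theta$. Coupling it to $\cL$, the total ordering forces $\cM_{1/\lambda}\le\cM'\le\cM_\lambda$ for $\lambda>1$. Take means and let $\lambda\to1$ to get $\E\cM'=\E\cM$. As the two defects are ordered, they are equal.

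If $\theta=0$, Lemma \ref{LGain} gives (D4) with the same constants for all the $\cM_\lambda$. Proposition \ref{PWeak} with $\lambda\to\infty$ shows that the gain vanishes. This proves uniqueness, together with (a) and (b). Part (c) is \eqref{EMean}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TLim}]
By Lemma \ref{LComp} and Theorem \ref{TClass}, all subsequential limits equal $(\cL,\cL^\theta)$.

If $n^{2/3}\Xi_n\to\infty$, cut the diagonal into pieces of length $m=\lceil C_1\Xi_n^{-3/2}\rceil=o(n)$, with $C_1$ large. By Lemma \ref{LGain} and (L6), the passage times across the pieces exceed $4m$ by at least $m^{1/3}$ in mean, and have variance $O(m^{2/3})$. They are independent, so superadditivity and Chebyshev's inequality give the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CApp}]
For (a), by Theorem \ref{TLim}, it remains to check that $F_\theta\ne F_0$ when $\theta>0$. Otherwise $\cL^\theta(0,0;0,1)=\cL(0,0;0,1)$ a.s., since $\cL^\theta\ge\cL$. Then there is no gain along the $\cL$-geodesic between any rational times $0<s<t<1$. The profiles at these times are independent of the noise between them. By the Brownian Gibbs property, each can be raised by an arbitrarily high narrow bump at any point. So, given that noise, the positions of the geodesic at times $s$ and $t$ have full support. Hence $\cL^\theta=\cL$, contradicting Theorem \ref{TClass}(c).

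For (b), under the usual coupling, $J_t\ge m$ if and only if $\omega'(1,1)+T'((1,1),(m,m))\le t$ \cite{Sep}. Apply Theorem \ref{TLim} with $m=\lceil t/4-2^{-4/3}t^{1/3}x\rceil$ in place of $n$, and use $\Xi\sim16(\frac14-j)$.
\end{proof}

\end{document}
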